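\documentclass[letterpaper,11pt]{article}

\usepackage[width=172mm,height=224mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newcommand{\BQP}{\mathrm{BQP}}
\newcommand{\QMA}{\mathrm{QMA}}
\newcommand{\QCMA}{\mathrm{QCMA}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\EXP}{\mathrm{EXP}}
\newcommand{\wns}{w_{\mathrm{ns}}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sin}{S_{\mathrm{in}}}
\newcommand{\pass}{\mathrm{pass}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ket}[1]{\lvert#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
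\newtheorem{remark}{Remark}

\title{Verifying Quantum Computation against No-Signaling Provers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Efficient entangled provers can convince a classical verifier
  of the result of a quantum computation.
  The known soundness proofs for such protocols assume
  that dishonest provers obey quantum mechanics.
  Soundness against all no-signaling provers removes this assumption,
  but the known proof systems with that property
  require honest provers of far greater computational power.

  This paper shows that both properties can be had at once.
  Every language in $\QMA$, and in particular every language in $\BQP$,
  has a one-round proof system with a classical verifier and polynomially many provers
  in which the honest provers run in quantum polynomial time, given copies of a witness,
  and every no-signaling strategy has exponentially small probability of cheating.
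  The proof constructs a game whose no-signaling value
  determines the ground energy of a given local Hamiltonian
  within an inverse-polynomial error.
  As an application, subexponentially secure quantum homomorphic encryption
  gives a two-message classical argument for $\QMA$ in the plain model.
\end{abstract}

\section{Introduction}

\subsection{Background}

A strategy for several provers is \emph{no-signaling}
if the joint answers of any group of provers
reveal nothing about the questions sent to the others.
Every strategy based on shared entanglement has this property,
and so do many strategies that quantum mechanics forbids~\cite{PR94}.
A proof system that is sound against no-signaling provers
therefore rests only on the impossibility of communication.

When the honest provers have unlimited computational power,
much is known about such systems.
Ito, Kobayashi and Matsumoto~\cite{IKM09} showed that two provers and one round suffice for $\PSPACE$,
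and Ito~\cite{Ito10} proved the matching upper bound.
Holden and Kalai~\cite{HK20} extended the upper bound
to $O(\sqrt{\log n})$ provers with negligible error.
With polynomially many provers the class is $\EXP$,
as proved by Kalai, Raz and Rothblum~\cite{KRR14}.
Their honest provers run in time polynomial in that of the computation being verified.
This made no-signaling proofs a basic tool for delegating classical computation.

The original motivation for no-signaling provers was quantum,
and it is natural to ask for the same result for quantum computation.
Since $\BQP\subseteq\QMA\subseteq\PSPACE$, the protocols above apply to these classes.
However, a quantum computer is not known to be able to play the honest provers in them.
Protocols with efficient quantum provers do exist.
They were found for $\BQP$ by Reichardt, Unger and Vazirani~\cite{RUV13} and McKague~\cite{McK16},
and for $\QMA$ by Ji~\cite{Ji16} and Grilo~\cite{Gri19}, among others.
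Their analyses use rigidity theorems,
which identify the state and the measurement operators of successful provers.
A no-signaling strategy has neither a state nor operators,
and it can win the CHSH and Magic Square games with certainty.
These protocols thus verify a quantum computer only for a verifier who already believes quantum mechanics.

For key distribution, the corresponding assumption
was removed by Barrett, Hardy and Kent~\cite{BHK05}.
Whether it can be removed for delegated quantum computation
has remained unclear; see the discussion by Gilligan-Lee~\cite{GL21}.
Can efficient quantum provers convince a verifier who trusts only the no-signaling principle?

The question also matters in cryptography.
Homomorphic encryption turns a one-round no-signaling proof
into a two-message argument with a single prover~\cite{BMW98,ABOR00,KRR13}.
Mahadev's classical argument for quantum computation~\cite{Mah18v} has four messages,
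and so does the compilation of two-prover entangled games
by Kalai, Lombardi, Vaikuntanathan and Yang~\cite{KLVY23}.
Two messages suffice in the quantum random oracle model~\cite{ACGH20,CCY20}.
A recent preprint~\cite{NI26} gives a non-interactive, privately verifiable argument
for $\BQP$ in the plain model.
For $\QMA$, Barhoush, Morimae, Nishimaki and Yamakawa~\cite{BMNY26}
give a black-box barrier to adaptively sound non-interactive arguments,
and they leave open whether even statically sound ones can be constructed.

\subsection{Our results}

The answer to the question above is yes, even for $\QMA$ and in one round.

\begin{theorem} \label{thm:main}
  Let $L\in\QMA$ and let $t$ be a polynomial.
  There is a one-round proof system with polynomially many provers
  and a classical polynomial-time verifier
  such that the following hold for inputs $x$ of length $n$.
  \begin{enumerate}[(i)]
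  \item If $x\in L$, efficient entangled provers with polynomially many copies of a witness
    are accepted with probability at least $1-2^{-t(n)}$.
  \item If $x\notin L$, every no-signaling strategy is accepted with probability at most $2^{-t(n)}$.
  \item The distribution of the questions depends only on $n$.
  \end{enumerate}
\end{theorem}

Taking the witness to be empty gives:

\begin{corollary}
  Every language in $\BQP$ has a one-round multi-prover proof system
  with a classical verifier and quantum polynomial-time honest provers
  that is unconditionally sound against no-signaling provers.
\end{corollary}

Both statements also hold for promise problems, with the same proofs.
They follow from a theorem about a single Hamiltonian.
We write $\lambda(H)$ for the least eigenvalue of $H$
and $\wns(G)$ for the no-signaling value of a game $G$.
Pauli Hamiltonians are a normal form for $5$-local Hamiltonians, defined in Section~\ref{sec:tools}.

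\begin{theorem} \label{thm:game}
  Given a Pauli Hamiltonian $H$ of size $(N,J)$ and a rational $0<\delta<1$,
  one can construct a one-round multi-prover game $G$ with the following properties.
  \begin{enumerate}[(i)]
  \item Efficient entangled provers, one of whom holds an $N$-qubit state $\rho$,
    are accepted with probability at least $\frac12-\frac{1}{512}\tr(H\rho)-\delta$.
  \item $\wns(G)\le\frac12-\frac{1}{512}\lambda(H)+\delta$.
  \end{enumerate}
  The number of provers and the running times of the verifier and the honest provers
  are polynomial in $N$, $J$ and $1/\delta$.
  The questions and the honest shared state depend only on $N$, $J$ and $\delta$.
\end{theorem}

The shared state is a tensor product of states of at most $14$ qubits.
All provers but one perform only Pauli measurements on at most four qubits at a time.
The polynomials are very large, and we do not try to optimize them.

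\begin{theorem} \label{thm:argument}
  Assume that there is a quantum homomorphic encryption scheme
  with a classical client and subexponential security
  (see Section~\ref{sec:argument}).
  Then every $L\in\QMA$ has a two-message argument in the plain model
  with a classical verifier, classical messages and an efficient quantum prover.
  The first message depends only on the input length $n$.
  The soundness error is at most $2^{-n}$ for all large $n$,
  even if the prover chooses $x\in\{0,1\}^n$ after seeing the first message.
\end{theorem}

Such schemes are obtained from the subexponential hardness of learning with errors~\cite{Mah18h,Bra18}.
The contribution of Theorem~\ref{thm:argument} is that it covers $\QMA$.
In view of~\cite{NI26} we claim no priority for its $\BQP$ case,
and we do not compare the assumptions or methods of that work with ours.
Our proof uses complexity leveraging:
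the security parameter grows with $n$, and the reduction loses an exponential factor.
This is how it avoids the barrier of~\cite{BMNY26}.

We now describe the idea behind Theorem~\ref{thm:game}.
One prover teleports $\rho$ to other provers, who measure it in random Pauli bases.
For a no-signaling strategy, the resulting statistics define a Hermitian operator of trace one.
This operator need not be positive semidefinite,
so its ``energy'' may lie below $\lambda(H)$.
To exclude this, we attach to the measuring provers a network of further provers
that \emph{could} run a quantum circuit estimating the energy.
The verifier never runs the circuit, which would require adaptive questions.
But a no-signaling strategy must assign nonnegative probabilities to its outcomes,
and this gives the required inequality.

Two things are needed to show that the network would compute correctly.
First, each site of the network is operated by seven provers who share its qubits through the Steane code.
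Any one of them is redundant, so their questions can be changed one at a time.
This expresses an entangling measurement as a linear function of single-qubit statistics,
up to an error term that vanishes unless a local check fails.
Second, these error terms must not be amplified.
Bounds of the form ``each check fails with small probability'' do not suffice for our argument,
because the linear functions involved have exponentially large norm.
We provide many interchangeable teams for every site, wire them together at random,
and test all resulting networks but one.
No-signaling then implies that any $d$ checks fail together in the remaining network
with probability exponentially small in $d$.

Several ingredients are borrowed.
Distributing a witness among provers by a quantum code is due to Fitzsimons and Vidick~\cite{FV15}
(see also~\cite{Ji16}), and teleporting it to a measuring prover is used in~\cite{Gri19}.
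The network uses gate teleportation~\cite{GC99},
and the single-qubit estimator is the classical shadow of~\cite{HKP20}.
That no-signaling and local quantum measurements lead to a possibly nonpositive operator
is familiar from Gleason-type theorems~\cite{BBBEW10}.
Testing at random to make joint failures exponentially unlikely is in the spirit of~\cite{KRR14},
and the sum over sets of failures resembles the fault-path expansion of~\cite{AGP06}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains the definitions and the known results that we use.
Section~\ref{sec:main} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:game},
which is proved in Section~\ref{sec:game}.
Section~\ref{sec:argument} proves Theorem~\ref{thm:argument}.
Section~\ref{sec:conclusion} lists some open problems.

\section{Preliminaries} \label{sec:prelim}

We write $[k]=\{1,\dots,k\}$.
The operator norm is $\norm{\cdot}$ and the trace norm is $\norm{\cdot}_1$.

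\subsection{Definitions on games}

A \emph{$k$-prover one-round game} $G$ has finite question sets $Q_1,\dots,Q_k$
and finite answer sets $A_1,\dots,A_k$.
The verifier uses private randomness to choose $q=(q_1,\dots,q_k)$,
sends $q_j$ to prover $j$, and receives $a=(a_1,\dots,a_k)$.
It accepts with a probability determined by $a$ and its randomness.

A \emph{strategy} gives a distribution $p(\cdot\mid q)$ on answers
for every $q\in Q_1\times\dots\times Q_k$,
whether or not the verifier ever asks $q$.
It is \emph{no-signaling} if, for every $j$,
the marginal distribution of $(a_i)_{i\ne j}$ does not depend on $q_j$.
It follows that the answers of any set of provers
have a distribution depending only on their own questions.
The \emph{no-signaling value} $\wns(G)$ is the largest acceptance probability of such a strategy.

We use the following \emph{conditioning property}.
Fix the questions of some of the provers, and condition on answers of theirs that have positive probability.
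Then the remaining provers have a no-signaling strategy.
Indeed, the probability of the conditioning event does not depend on the remaining questions,
so the linear equations defining no-signaling are preserved.

\subsection{Definitions on interactive proof systems}

A \emph{one-round proof system} assigns a game to each input $x$.
Its verifier is a single classical randomized algorithm running in time polynomial in $\abs{x}$.
We let it sample uniformly from finite sets;
using fair coins instead changes all probabilities by an arbitrarily small exponential amount.
A malformed answer is read as a fixed well-formed one.

Honest provers are \emph{efficient} if their shared state is prepared in quantum polynomial time
and each of them computes its answer in quantum polynomial time
from $x$, its question and its own qubits.
For a language in $\QMA$, they also receive polynomially many copies of a witness,
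that is, of a state accepted with probability at least $2/3$ by a fixed $\QMA$ verifier.

\subsection{Local Hamiltonians and quantum measurements} \label{sec:tools}

A \emph{Pauli string} is a tensor product of the matrices $I,X,Y,Z$.
Its \emph{weight} $\abs{P}$ is the number of factors other than $I$.
A \emph{Pauli Hamiltonian of size $(N,J)$}, where $J$ is a power of two, is an operator
$H=\frac1J\sum_{i=1}^J\pm P_i$
in which each $P_i$ is a Pauli string on $N$ qubits of weight at most $5$.
In particular $\norm{H}\le1$.

\begin{theorem}[Kitaev~\cite{KSV02}] \label{thm:kitaev}
  For every $L\in\QMA$ there are polynomial-time computable, polynomially bounded functions $N,J,g$
  and a polynomial-time map from $x\in\{0,1\}^n$
  to a Pauli Hamiltonian $H_x$ of size $(N(n),J(n))$ and a rational number $b_x$, such that:
  \begin{itemize}
  \item if $x\in L$, a state $\rho$ with $\tr(H_x\rho)\le b_x$
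    can be prepared in quantum polynomial time from polynomially many copies of a witness;
  \item if $x\notin L$, then $\lambda(H_x)\ge b_x+1/g(n)$.
  \end{itemize}
\end{theorem}

Here $\rho$ is the history state of the amplified verifier.
To bring Kitaev's Hamiltonian into our normal form,
expand it in Pauli strings, scale it so that the absolute values of the coefficients sum to at most $1/2$,
round the coefficients to even multiples of $1/J$, and pad with pairs $+I,-I$.

\begin{theorem}[Marriott and Watrous~\cite{MW05}] \label{thm:mw}
  Let $V$ be a unitary circuit with a quantum input, work qubits initialized to $\ket0$ and one output bit,
  which accepts a state $\rho$ with probability $\tr(A\rho)$.
  There is a procedure that uses $V$ and $V^\dagger$ a total of $t$ times on one copy of $\rho$
  and outputs $j\in\{0,\dots,t\}$ with probability
  $\tr\bigl(\binom tj A^j(I-A)^{t-j}\rho\bigr)$.
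  Between these uses, it only measures the output bit or whether all work qubits are zero.
\end{theorem}

This is the procedure in their proof of error reduction for $\QMA$.

A \emph{context} on $d$ qubits is a maximal set $B$ of pairwise commuting Pauli strings.
It has $2^d$ elements.
An \emph{outcome} of $B$ is a map $\chi\colon B\to\{\pm1\}$
such that $\chi(P)\chi(Q)=\pm\chi(R)$ whenever $PQ=\pm R$, with the same sign.
The $2^d$ outcomes label the joint eigenvectors of $B$, whose projectors are
\[
  \Pi(B,\chi)=2^{-d}\sum_{P\in B}\chi(P)P.
\]
The pointwise product of three outcomes is again an outcome.
Orthonormality of the eigenvectors gives
\begin{equation} \label{eq:orth}
  \one[\chi'=\chi]=2^{-d}\sum_{P\in B}\chi(P)\chi'(P).
\end{equation}

The \emph{Steane code}~\cite{Ste96} encodes one qubit into seven,
which we index by the points $j\in[7]$ of the Fano plane.
Its stabilizer is generated by the products of $X$, and of $Z$, over complements of lines.
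Each line has three points, and each point is avoided by some line.
We need one property of the code.
For every line $\Lambda$ and $\sigma\in\{I,X,Y,Z\}$,
applying the transpose $\sigma^\top$ to each qubit of $\Lambda$
acts as $\sigma$ on the encoded qubit.
(The transpose corrects the sign of $Y$.)

Finally, suppose that a qubit is measured with a uniformly random $\sigma\in\{X,Y,Z\}$
and the result is $a\in\{\pm1\}$.
Its \emph{shadow}~\cite{HKP20} is the matrix $S=(I+3a\sigma)/2$.
We have $\tr S=1$ and $\norm{S}_1=3$.
If several qubits are measured in this way with independent choices of $\sigma$,
the tensor product of their shadows has expectation equal to their joint state.

\section{Proof of Theorem~\ref{thm:main}} \label{sec:main}

Take $H_x$ and $b_x$ from Theorem~\ref{thm:kitaev}.
Let $G$ be the game of Theorem~\ref{thm:game} for $H_x$ with $\delta=1/(2048g(n))$,
and put $\theta=\frac12-\frac{b_x}{512}-2\delta$.
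If $x\in L$, the honest provers win $G$ with probability at least $\theta+\delta$.
If $x\notin L$, then $\wns(G)\le\theta-\delta$.

The verifier plays $r=\lceil t(n)/\delta^2\rceil$ copies of $G$ simultaneously,
with independent randomness and \emph{disjoint} sets of provers.
It accepts if at least $\theta r$ copies are won.
Honest provers play the copies independently, so completeness follows from Hoeffding's inequality.

For soundness, condition on the randomness and the answers in the first $i-1$ copies.
By the conditioning property, the provers of copy $i$ have a no-signaling strategy,
and their verifier has fresh randomness.
They therefore win with conditional probability at most $\theta-\delta$.
By the Azuma--Hoeffding inequality,
the acceptance probability is at most $e^{-2r\delta^2}\le2^{-t(n)}$.
The questions depend only on $N(n)$, $J(n)$, $\delta$ and $r$, hence only on $n$.
\qed

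\section{Expressing ground energy by no-signaling value} \label{sec:game}

We now prove Theorem~\ref{thm:game}.

\subsection{A network that can estimate the energy}

A \emph{network} has \emph{sites} $1,\dots,m$.
Each site has between one and four \emph{ports}, and each port stands for a qubit.
Of the ports, $N$ are \emph{inputs}.
The others are paired into \emph{links}.
A link $e$ joins ports of two different sites, which are then called \emph{neighbors}.
It carries a two-qubit density matrix $\tau_e$, which is one of the pure states
\[
  \ket{00},\qquad \ket\Phi=(\ket{00}+\ket{11})/\sqrt2,\qquad (I\otimes T)\ket\Phi,
\]
where $T=\mathrm{diag}(1,e^{i\pi/4})$.
There are at most $2m$ links.

A \emph{program} measures the sites in order.
It specifies a context $B_v$ on the ports of site $v$
as a function of the earlier outcomes $\chi_1,\dots,\chi_{v-1}$.
It also specifies an output $f(\chi)\in[0,1]$ for each sequence $\chi=(\chi_1,\dots,\chi_m)$.
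Its \emph{effect} is the operator $M$ on the inputs defined by
\begin{equation} \label{eq:effect}
  \tr(M\rho)=\sum_\chi f(\chi)
  \tr\Bigl[\Bigl(\bigotimes_v\Pi(B_v,\chi_v)\Bigr)\Bigl(\rho\otimes\bigotimes_e\tau_e\Bigr)\Bigr].
\end{equation}
For a state $\rho$, this is the expected output.
By linearity, (\ref{eq:effect}) holds for all matrices $\rho$.

\begin{lemma} \label{lem:network}
  Given $N$, $J$ and $\delta$, one can construct, in time polynomial in $N$, $J$ and $1/\delta$,
  a network with the following property.
  For every Pauli Hamiltonian $H$ of size $(N,J)$ there is a program whose effect $M$ satisfies
  \[
    \norm[\big]{3M-\bigl(H-\lambda(H)I+\delta I\bigr)}\le\delta\,3^{-N}.
  \]
\end{lemma}

\begin{proof}
  We first construct a circuit.
  Let $V$ write a description of $H$ on work qubits using $X$ gates,
  prepare a uniform superposition over $i\in[J]$,
  and perform the Hadamard test of the $i$th term $\pm P_i$.
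  Its acceptance operator is $A=(I+H)/2$.
  Apply Theorem~\ref{thm:mw} with $t=\lceil2\delta^{-2}\ln(2\cdot3^N/\delta)\rceil$,
  and defer all measurements by copying their results to fresh wires.
  Toffoli gates are exact products of Clifford and $T$ gates,
  so the whole circuit consists of two-qubit Clifford gates and $T$ gates,
  followed by measurement of every wire.
  The positions of the gates do not depend on $H$; only the choice of the Clifford gates does.

  From the result $j$, form $\hat h=2j/t-1$,
  and output $\frac13\max\{\hat h-\lambda+\delta,0\}\in[0,1]$, where $\lambda=\lambda(H)$.
  The operator $M$ giving the expected output is a function of $H$.
  On an eigenvector with eigenvalue $h\ge\lambda$,
  the number $\hat h$ is the average of $t$ independent signs of mean $h$.
  The corresponding eigenvalue of $3M-(H-\lambda I+\delta I)$ is therefore
  \[
    0\le\EE\max\{\lambda-\delta-\hat h,0\}\le2\Pr[\hat h\le h-\delta]\le2e^{-t\delta^2/2}\le\delta\,3^{-N}.
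  \]

  It remains to run the circuit on a network by gate teleportation~\cite{GC99}.
  Insert identity gates so that every wire begins with a Clifford gate and no two $T$ gates are consecutive.
  The sites are, in order:
  a one-port site for each wire initialized to $\ket0$;
  a site for each Clifford gate, with an in-port and an out-port for each of its two wires;
  and a one-port site for each final measurement.
  The first in-port of an input wire is an input of the network.
  The first in-port of any other wire is linked to its initial site by $\ket{00}$.
  Each out-port is linked to the next port on its wire by $(I\otimes E)\ket\Phi$,
  where $E=T$ if a $T$ gate lies between them and $E=I$ otherwise.

  The program measures the initial sites with $Z$.
  From then on it maintains the following invariant:
  the first unmeasured ports of the wires hold the current state of the circuit,
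  up to a known single-qubit Clifford gate $D_i$ on each wire $i$.
  At the site of a gate $U$ on wires $i$ and $i'$,
  apply $U(D_i\otimes D_{i'})^\dagger$ to the in-ports,
  and measure each in-port together with its out-port in the Bell basis.
  A Clifford gate followed by Bell measurements is the measurement of a context.
  Its outcome is uniform, whatever the state.
  Each wire is teleported with a known Pauli error $\sigma$ and is then acted on by $E$.
  Since $E\sigma=(E\sigma E^\dagger)E$ and $E\sigma E^\dagger$ is a Clifford gate,
  the invariant is restored.
  At the final site of wire $i$, measure $D_iZD_i^\dagger$, which is a Pauli matrix up to sign.
  These last results have the output distribution of the circuit, so the effect is $M$.
\end{proof}

\subsection{The game}

Fix the network of Lemma~\ref{lem:network}.
Let $C$ be the absolute constant of Lemma~\ref{lem:run} below, and set
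\[
  \varepsilon=\frac{1}{\lceil36Cm/\delta\rceil},\qquad
  K=\varepsilon^{-200},\qquad
  \ell=\bigl\lceil162\,\varepsilon^{-2}\ln(64mK/\delta)\bigr\rceil.
\]
A port on a link has \emph{positions} $1,\dots,\ell$.
An input port has the single position $1$.

\paragraph{Provers.}
For each site $v$ and each $i\in[K]$ there is a \emph{team} $(v,i)$ of seven provers,
indexed by the points of the Fano plane.
There is one further prover, the \emph{source}.

\paragraph{Questions.}
The verifier chooses an independent uniform permutation $\pi_v$ of $[K]$ for each site $v$.
For $r\in[K]$, \emph{run} $r$ consists of the teams $(v,\pi_v(r))$, $v\in[m]$.
The following \emph{data} are chosen independently for each run.
\begin{itemize}
\item For each link $e$, a uniform \emph{index} $s_e\in[\ell]$.
  We write $s_p=s_e$ for both ports $p$ of $e$, and $s_p=1$ for an input port $p$.
\item For each port $p$ and each position $s$, a uniform \emph{letter} $\sigma_{p,s}\in\{X,Y,Z\}$.
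\item For each prover of the run, a \emph{mode}.
  A mode at site $v$ is either the symbol $\star$ or a context on the ports of $v$.
  In runs $2,\dots,K$ the modes are independent and uniform.
  In run $1$ all modes are $\star$.
\end{itemize}
A prover at site $v$ in run $r$ is sent its mode
and the \emph{addresses} $\pi_w(r)$ of the neighbors $w$ of $v$.
It is not told $r$.
In mode $\star$ it is also sent all letters at the ports of $v$, but no indices,
and it answers with a sign for every port of $v$ and every position.
In mode $B$ it is also sent the indices at the ports of $v$, but no letters,
and it answers with an outcome of $B$.
The source is sent $\pi_v(1)$ for each site $v$ with an input port.
It answers with a Pauli string $\kappa$ on $N$ qubits.

\paragraph{Checks.}
Fix a run and a site $v$, and let $P$ be a Pauli string on the ports of $v$.
Call $P$ \emph{visible} if $P_p\in\{I,\sigma_{p,s_p}\}$ for every port $p$ of $v$.
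A prover at $v$ \emph{has a value} for $P$ in two cases.
If its mode is a context containing $P$ and its answer is $\chi$, the value is $\chi(P)$.
If its mode is $\star$ and $P$ is visible,
the value is the product of its signs at $(p,s_p)$ over the ports with $P_p\ne I$.
For a line $\Lambda$, let $\val_\Lambda(P)$ be the product of the values of the three provers on $\Lambda$.

The \emph{site check} at $v$ fails if there is a $P$ for which all seven provers have a value
and $\val_\Lambda(P)$ is not the same for all lines $\Lambda$.

Fix a line $\Lambda_0$.
If all seven modes at $v$ are $\star$,
let $a_{p,s}$ be the product of the signs at $(p,s)$ given by the provers on $\Lambda_0$, and put
\[
  S_{p,s}=\tfrac12(I+3a_{p,s}\sigma_{p,s}),\qquad S_p=S_{p,s_p}.
\]
If all fourteen modes at the ends of a link $e=\{p,p'\}$ are $\star$, put
\[
  \Delta_e=\frac1\ell\sum_{s=1}^\ell S_{p,s}\otimes S_{p',s}-\tau_e.
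\]
The \emph{link check} at $e$ fails if these modes are all $\star$
and $\abs{\tr(P\Delta_e)}>\varepsilon$ for some two-qubit Pauli string $P$.
The numbers involved lie in $\mathbb{Q}(\sqrt2)$, so the comparison can be made exactly.

\paragraph{Decision.}
The verifier rejects if any check fails in any of the runs $2,\dots,K$.
We write $\pass$ for the indicator that none does.
Otherwise, let $\Sin$ be the tensor product of the matrices $S_p$ of run $1$ over the input ports.
The verifier accepts with probability
\begin{equation} \label{eq:score}
  \frac12-\frac{1}{512}\tr(\kappa H\kappa\,\Sin).
\end{equation}
Each term of $H$ has weight at most $5$.
Hence the trace is computable in polynomial time and has absolute value at most $3^5<256$.

\subsection{The honest provers}

For each link $e$ between sites $v$ and $w$, each $(i,i')\in[K]^2$ and each position,
the teams $(v,i)$ and $(w,i')$ share a copy of $\tau_e$.
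For each input port at a site $v$ and each $i\in[K]$,
the team $(v,i)$ shares a copy of $\ket\Phi$ with the source.
Every qubit given to a team is encoded in the Steane code, with one share for each prover.

The addresses tell a prover which of its qubits belongs to port $p$ and position $s$.
In mode $\star$, it measures each such qubit with $\sigma_{p,s}^\top$.
In mode $B$, it measures the qubits at $(p,s_p)$ with the projectors $\Pi(B,\chi)^\top$.
The source teleports $\rho$ to the teams named in its question and reports the Pauli error $\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:game}(i)]
  Whenever a prover has a value for $P$, that value is the result of measuring $P^\top$ on its shares.
  On each line these observables multiply to the encoded $P$.
  So the site checks never fail, and $S_{p,s}$ is a shadow of the corresponding encoded qubit.

  For a link whose fourteen modes are $\star$,
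  the numbers $\tr(P(S_{p,s}\otimes S_{p',s}))$, $s\in[\ell]$,
  are independent, lie in $[-9,9]$ and have mean $\tr(P\tau_e)$.
  By Hoeffding's inequality and a union bound, some link check fails with probability at most
  $K\cdot2m\cdot16\cdot2e^{-\ell\varepsilon^2/162}\le\delta$.

  Given $\kappa$, the encoded inputs of run $1$ are in the state $\kappa\rho\kappa$.
  Hence (\ref{eq:score}) has expectation $\frac12-\frac1{512}\tr(H\rho)$.
  As (\ref{eq:score}) lies in $[0,1]$, the checks reduce this by at most $\delta$.
  The assertions about efficiency and about dependence on $H$ are clear from the construction.
\end{proof}

\subsection{Positivity in a single run}

In this subsection we consider the $7m$ provers of one run, with fixed addresses
and an arbitrary no-signaling strategy.
We write $\EE$ for the expectation when the indices, letters and modes are all independent and uniform.
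We write $\EE_\star$ for the expectation when all modes are instead set to $\star$.
Let $\mathcal{C}$ be the set of checks, one for each site and each link, so that $\abs{\mathcal{C}}\le3m$.
Let $\phi_c$ be the indicator that check $c$ fails.

\begin{lemma} \label{lem:run}
  There is an absolute constant $C\ge1$, independent of $\ell$ and $\varepsilon$,
  such that the effect $M$ of every program satisfies
  \[
    \EE_\star\tr(M\Sin)\ge
    -\sum_{\emptyset\ne D\subseteq\mathcal{C}}C^{\abs{D}}\,\EE\prod_{c\in D}(\varepsilon+\phi_c).
  \]
\end{lemma}

The proof needs some notation and two claims.
The \emph{record} of a site consists of its letters, its seven modes and its seven answers.
A \emph{$v$-variable} is a real function of the indices and the record of $v$.
For $v$-variables we write $\xi\equiv\xi'$ if $\EE[\xi\Theta]=\EE[\xi'\Theta]$
for every function $\Theta$ of the indices and the records of the sites other than $v$.

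Let $n_v$ be the number of seven-tuples of modes at $v$.
It is at most an absolute constant $n_0$, because a site has at most four ports.
For such a tuple $\mu$, define the $v$-variable
\[
  \langle\mu\rangle_v=n_v\cdot\one[\text{the modes at $v$ are }\mu].
\]
Multiplying by $\langle\mu\rangle_v$ inside $\EE$ amounts to setting the modes at $v$ to $\mu$.
A product containing a zero factor is zero even if another factor is undefined.
We write $\star^7$ and $B^7$ for constant tuples.

\begin{claim} \label{claim:ns}
  Suppose that $\mu$ and $\mu'$ differ only in coordinate $j$.
  Let $g$ be a function of the indices, the letters at $v$,
  and the answers of the provers at $v$ other than $j$.
  Then $\langle\mu\rangle_v\,g\equiv\langle\mu'\rangle_v\,g$.
  Moreover, $\langle\mu\rangle_v\equiv1$ for every $\mu$.
\end{claim}

\begin{proof}
  Fix the indices, all letters and the modes at the other sites.
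  Passing from $\mu$ to $\mu'$ changes the question of one prover,
  whose answer does not enter $g\Theta$.
  The first assertion is therefore the no-signaling condition.
  Taking $g=1$ shows that all the $\langle\mu\rangle_v$ are equivalent, and their average is $1$.
\end{proof}

For a context $B$ at $v$ and an outcome $\chi$, define the $v$-variables
\[
  \alpha_v(B,\chi)=\langle B^7\rangle_v\,\one[\bar\chi=\chi],\qquad
  \beta_v(B,\chi)=\langle\star^7\rangle_v\tr\Bigl[\Pi(B,\chi)\bigotimes_{p\text{ at }v}S_p\Bigr].
\]
Here $\bar\chi$ is the product of the outcomes reported by the provers on $\Lambda_0$, which is an outcome of $B$.
Thus $\alpha_v$ describes what the team answers when it is asked to measure $B$,
and $\beta_v$ is the prediction made from its shadows.
The variable $\beta_v$ may be negative, whereas
\begin{equation} \label{eq:alpha}
  \alpha_v(B,\chi)\ge0,\qquad\sum_\chi\alpha_v(B,\chi)=\langle B^7\rangle_v\equiv1.
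\end{equation}

\begin{claim} \label{claim:site}
  There is a $v$-variable $\gamma_v(B,\chi)$ such that
  \[
    \beta_v(B,\chi)\equiv\alpha_v(B,\chi)+\gamma_v(B,\chi),\qquad
    \abs{\gamma_v(B,\chi)}\le162\,n_0\,\phi_v.
  \]
\end{claim}

\begin{proof}
  Let $v$ have $d$ ports.
  For $P\in B$ put $u(P)=3^{\abs{P}}\one[P\text{ is visible}]$.
  This is at most $81$, and its average over the letters at $v$ is $1$ for every choice of indices.
  In mode $\star^7$ we have $\tr[P\bigotimes_pS_p]=u(P)\val_{\Lambda_0}(P)$.
  Together with (\ref{eq:orth}), this gives
  \begin{align*}
    \beta_v(B,\chi)&=2^{-d}\sum_{P\in B}\chi(P)\,\langle\star^7\rangle_v\,u(P)\val_{\Lambda_0}(P),\\
    \alpha_v(B,\chi)&=2^{-d}\sum_{P\in B}\chi(P)\,\langle B^7\rangle_v\val_{\Lambda_0}(P)
    \equiv2^{-d}\sum_{P\in B}\chi(P)\,\langle B^7\rangle_v\,u(P)\val_{\Lambda_0}(P).
  \end{align*}
  The last step holds because in mode $B^7$ no question depends on the letters at $v$.

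  Fix $P\in B$.
  For $0\le j\le7$, let $\mu^j$ give mode $\star$ to the first $j$ provers and mode $B$ to the rest.
  Under $\mu^j$, all seven provers have a value for $P$ whenever $u(P)\ne0$.
  For $j\in[7]$ choose a line $\Lambda_j$ avoiding $j$, and put $\Lambda_8=\Lambda_0$.
  By Claim~\ref{claim:ns},
  \[
    \langle\mu^{j-1}\rangle_v\,u(P)\val_{\Lambda_j}(P)
    \equiv\langle\mu^j\rangle_v\,u(P)\val_{\Lambda_j}(P),\qquad j\in[7].
  \]
  The following sum therefore telescopes:
  \[
    \sum_{j=0}^7\langle\mu^j\rangle_v\,u(P)\bigl(\val_{\Lambda_{j+1}}(P)-\val_{\Lambda_j}(P)\bigr)
    \equiv\bigl(\langle\star^7\rangle_v-\langle B^7\rangle_v\bigr)u(P)\val_{\Lambda_0}(P).
  \]
  At most one term on the left is nonzero, and none is unless the site check fails.
  So the left side is at most $2\cdot81\,n_0\phi_v$ in absolute value.
  Multiply it by $2^{-d}\chi(P)$ and sum over $P\in B$ to obtain $\gamma_v(B,\chi)$.
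\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:run}]
  We first replace the link states by shadows.
  Apply (\ref{eq:effect}) with $\rho=\Sin$, and for each link $e=\{p,p'\}$ substitute
  \[
    \tau_e=\frac1\ell\sum_sS_{p,s}\otimes S_{p',s}-\Delta_e.
  \]
  Expand the tensor product, and let $F$ denote the set of links at which $-\Delta_e$ is chosen.
  When all modes are $\star$, no question depends on the indices.
  So the indices are independent and uniform given all letters and answers.
  Under $\EE_\star$, we may therefore replace the average at each $e\notin F$ by $S_p\otimes S_{p'}$.

  Let $U_F$ be the set of sites touched by $F$.
  The trace now factors over $U_F$ and the individual sites outside it.
  Since $\EE_\star[\,\cdot\,]=\EE[\,\cdot\,\prod_v\langle\star^7\rangle_v]$, we obtain
  \begin{equation} \label{eq:expand1}
    \EE_\star\tr(M\Sin)=\sum_F(-1)^{\abs{F}}\sum_\chi f(\chi)\,
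    \EE\Bigl[\zeta_F(\chi)\prod_{v\notin U_F}\beta_v(B_v,\chi_v)\Bigr],
  \end{equation}
  where $\zeta_\emptyset=1$ and
  \[
    \zeta_F(\chi)=\prod_{v\in U_F}\langle\star^7\rangle_v\cdot
    \tr\Bigl[\Bigl(\bigotimes_{v\in U_F}\Pi(B_v,\chi_v)\Bigr)
    \Bigl(\bigotimes_{e\in F}\Delta_e\otimes\bigotimes_pS_p\Bigr)\Bigr].
  \]
  The last product runs over the ports at $U_F$ that do not lie on a link of $F$.
  The variable $\zeta_F(\chi)$ depends only on the indices and the records of $U_F$.

  We always have $\norm{\Delta_e}_1\le10$.
  If the link check passes, expanding in Pauli strings gives $\norm{\Delta_e}_1\le16\varepsilon$.
  Using $\norm{S_p}_1=3$ and $\abs{U_F}\le2\abs{F}$, we get
  \begin{equation} \label{eq:zeta}
    \abs{\zeta_F(\chi)}\le(81n_0)^{2\abs{F}}\prod_{e\in F}16(\varepsilon+\phi_e).
  \end{equation}

  Next we replace shadows by actual measurements.
  In each term of (\ref{eq:expand1}) the sequence $\chi$ is fixed, and hence so are the contexts $B_v$.
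  For $v\notin U_F$, only the factor $\beta_v$ depends on the record of $v$.
  By Claim~\ref{claim:site} we may replace these factors, one at a time, by $\alpha_v+\gamma_v$.
  Expanding again gives
  \begin{equation} \label{eq:expand2}
    \EE_\star\tr(M\Sin)=\sum_F\ \sum_{W\subseteq[m]\setminus U_F}(-1)^{\abs{F}}\sum_\chi f(\chi)\,
    \EE\Bigl[\zeta_F(\chi)\prod_{v\in W}\gamma_v(B_v,\chi_v)
    \prod_{v\notin U_F\cup W}\alpha_v(B_v,\chi_v)\Bigr].
  \end{equation}
  The term with $F=W=\emptyset$ is nonnegative.

  For any other pair, let $D$ be the set of checks at the links of $F$ and the sites of $W$.
  Put $\Theta_D=\prod_{c\in D}(\varepsilon+\phi_c)$ and $C_1=16(81n_0)^2$.
  By (\ref{eq:zeta}), Claim~\ref{claim:site}, $0\le f\le1$ and $\alpha_v\ge0$,
  the absolute value of the $(F,W)$ term is at most
  \[
    C_1^{\abs{D}}\sum_\chi\EE\Bigl[\Theta_D\prod_{v\notin U_F\cup W}\alpha_v(B_v,\chi_v)\Bigr].
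  \]
  Here $\Theta_D$ does not depend on $\chi$ or on the records outside $U_F\cup W$.
  Carry out the sums in the order $\chi_m,\chi_{m-1},\dots,\chi_1$,
  recalling that $B_v$ depends only on $\chi_1,\dots,\chi_{v-1}$.
  If $v\notin U_F\cup W$, the sum over $\chi_v$ removes the factor $\alpha_v$, by (\ref{eq:alpha}).
  Otherwise the summand no longer depends on $\chi_v$, and the sum contributes a factor of at most $16$.
  Since $\abs{U_F\cup W}\le2\abs{D}$, the term is at most $(256C_1)^{\abs{D}}\EE\,\Theta_D$ in absolute value.
  Different pairs $(F,W)$ give different sets $D$, so the lemma holds with $C=256C_1$.
\end{proof}

\subsection{Joint failures are rare}

Now fix a no-signaling strategy for the whole game.
The \emph{symmetric experiment} is the same as the game,
except that the modes of run $1$ are also chosen independently and uniformly.
Thus the data of all $K$ runs are independent and identically distributed.
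The indicator $\pass$ still refers only to runs $2,\dots,K$.

\begin{lemma} \label{lem:rare}
  In the symmetric experiment, for every $D\subseteq\mathcal{C}$,
  \[
    \Pr[\pass=1\text{ and every check of $D$ fails in run }1]\le\varepsilon^{\abs{D}}.
  \]
\end{lemma}

\begin{proof}
  For a check $c$, let $V(c)$ be its one or two sites,
  and let $V^+(c)$ consist of these sites and their neighbors.
  Then $\abs{V^+(c)}\le8$.
  A site has at most four neighbors and lies in $V(c)$ for at most five checks,
  so it lies in $V^+(c)$ for at most $25$ checks.
  A greedy choice thus gives $D'\subseteq D$ with $\abs{D'}\ge\abs{D}/200$
  such that the sets $V^+(c)$, $c\in D'$, are pairwise disjoint.

  Choose any permutation $g_c$ of $[K]$ for each $c\in D'$.
  Transform the verifier's randomness as follows, for each $c\in D'$.
  \begin{itemize}
  \item Replace $\pi_w$ by $\pi_w\circ g_c^{-1}$ for all $w\in V^+(c)$.
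  \item For every $r$, move from run $r$ to run $g_c(r)$
    the letters and modes at the sites of $V(c)$
    and the indices of the links touching $V(c)$.
  \end{itemize}
  Different checks of $D'$ act on disjoint parts of the randomness.
  The transformation is a bijection, so it preserves the uniform distribution.

  A team at a site of $V(c)$ moves from run $r$ to run $g_c(r)$
  together with its neighboring teams and with all data that it is sent.
  Its questions are therefore unchanged.
  By no-signaling, the joint distribution of the answers
  of all teams at the sites in $\bigcup_{c\in D'}V(c)$ is unchanged as well.
  For fixed answers, check $c$ fails in run $g_c(r)$ after the transformation
  exactly when it failed in run $r$ before.

  Let $R_c\subseteq[K]$ be the set of runs in which $c$ fails.
  We have shown that $(R_c)_{c\in D'}$ and $(g_c(R_c))_{c\in D'}$ have the same distribution.
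  Hence the $K^{\abs{D'}}$ disjoint events ``$R_c=\{r_c\}$ for all $c\in D'$'',
  for $(r_c)\in[K]^{D'}$, are equally likely.
  The event in the lemma implies the one with all $r_c=1$.
  Its probability is thus at most $K^{-\abs{D'}}\le\varepsilon^{\abs{D}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}(ii)]
  Let $\omega$ consist of the permutations, the data of runs $2,\dots,K$,
  and the answers of all provers outside run $1$, including the source.
  By no-signaling, $\omega$ is independent of the data of run $1$,
  and it has the same distribution in the game and in the symmetric experiment.
  It determines $\pass$ and $\kappa$.
  Given $\omega$, the provers of run $1$ have fixed addresses
  and, by the conditioning property, a no-signaling strategy.

  Put $\lambda=\lambda(H)$.
  The operator $\kappa H\kappa$ is a Pauli Hamiltonian of size $(N,J)$ with least eigenvalue $\lambda$.
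  Let $M_\kappa$ be the effect given for it by Lemma~\ref{lem:network}.
  Since $\tr\Sin=1$ and $\norm{\Sin}_1=3^N$, we always have
  \[
    \tr(\kappa H\kappa\,\Sin)-\lambda\ge3\tr(M_\kappa\Sin)-2\delta.
  \]
  Apply Lemma~\ref{lem:run} for each $\omega$, multiply by $\pass$, and average over $\omega$:
  \[
    \EE_{\mathrm{game}}\bigl[\pass\cdot(\tr(\kappa H\kappa\,\Sin)-\lambda)\bigr]\ge
    -2\delta-3\sum_{\emptyset\ne D\subseteq\mathcal{C}}C^{\abs{D}}\,
    \EE_{\mathrm{sym}}\Bigl[\pass\cdot\prod_{c\in D}(\varepsilon+\phi_c)\Bigr].
  \]
  Here $\EE_{\mathrm{sym}}$ refers to the symmetric experiment, and $\phi_c$ to its run $1$.
  Expanding the product and using Lemma~\ref{lem:rare}
  bounds the last expectation by $(2\varepsilon)^{\abs{D}}$.
  The sum over $D$ is then at most
  \[
    (1+2C\varepsilon)^{3m}-1\le e^{\delta/6}-1\le\delta/3.
  \]
  So the right side above is at least $-3\delta$.
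  By (\ref{eq:score}), the acceptance probability equals
  \[
    \Bigl(\frac12-\frac\lambda{512}\Bigr)\Pr[\pass=1]
    -\frac1{512}\EE_{\mathrm{game}}\bigl[\pass\cdot(\tr(\kappa H\kappa\,\Sin)-\lambda)\bigr]
    \le\frac12-\frac\lambda{512}+\delta.
    \qedhere
  \]
\end{proof}

\section{Proof of Theorem~\ref{thm:argument}} \label{sec:argument}

We first state the assumption.
A \emph{quantum homomorphic encryption scheme with a classical client}
has classical polynomial-time algorithms for key generation, encryption and decryption,
and a quantum polynomial-time evaluation algorithm.
Keys and ciphertexts are classical, and the keys may depend on a bound on the circuit size.
For security parameter $\nu$ we require the following.
\begin{description}
\item[Correctness.]
  Let $\mathsf{C}$ be a polynomial-size circuit with a classical input $q$,
  a quantum input register and a classical output.
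  Evaluate $\mathsf{C}$ on an encryption of $q$ and on that register, and decrypt the result.
  Jointly with any register entangled with the input,
  the result is within negligible trace distance of the result of running $\mathsf{C}$ directly.
\item[Subexponential security.]
  There is a constant $\gamma>0$ such that every family of polynomial-size quantum circuits with quantum advice,
  given the public and evaluation keys,
  distinguishes encryptions of two messages of equal length
  with advantage at most $2^{-\nu^\gamma}$ for all large $\nu$.
\end{description}
This notion of correctness is that of~\cite{KLVY23},
where it is noted to hold for the schemes of Mahadev~\cite{Mah18h} and Brakerski~\cite{Bra18}.

We use the compiler of~\cite{BMW98,ABOR00}, analyzed as in~\cite{KRR13}.
It needs the following elementary fact about strategies that signal very little.

\begin{lemma} \label{lem:round}
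  Let $p$ be a strategy for $k$ provers with questions and answers in $\{0,1\}^u$.
  Suppose that, for each $j$, changing $q_j$ changes the probability of each value of $(a_i)_{i\ne j}$
  by at most $\eta$.
  Then there is a no-signaling strategy $p''$ with
  $p(a\mid q)\le(1+k4^{ku}\eta)\,p''(a\mid q)$ for all $a$ and $q$.
\end{lemma}

\begin{proof}
  For $y\in(\{0,1\}^u)^k$, let $\hat p(y\mid q)=\sum_a(-1)^{y\cdot a}p(a\mid q)$.
  Let $q^y$ be obtained from $q$ by setting $q_j=0^u$ whenever $y_j=0^u$.
  Changing these questions one at a time shows that
  $\abs{\hat p(y\mid q)-\hat p(y\mid q^y)}\le\theta$, where $\theta=k2^{ku}\eta$.
  Define
  \[
    p'(a\mid q)=2^{-ku}\sum_y(-1)^{y\cdot a}\hat p(y\mid q^y).
  \]
  Then $\abs{p'(a\mid q)-p(a\mid q)}\le\theta$ and $\sum_ap'(a\mid q)=1$.
  Summing $p'$ over $a_j$ leaves only the terms with $y_j=0^u$, which do not depend on $q_j$.
  Hence $p''=(p'+\theta)/(1+2^{ku}\theta)$ is a no-signaling strategy with the required property.
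\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:argument}]
  Take the proof system of Theorem~\ref{thm:main} with $t(n)=2n+1$.
  Let it have $k$ provers, and pad all questions and answers to $u$ bits.
  Choose an increasing polynomial $\nu(n)\ge n$ with $k4^{ku}2^{-\nu^\gamma}\le1$.

  The verifier samples $q_1,\dots,q_k$, for which it needs only $n$.
  It encrypts each $q_j$ under an independent key,
  and sends the ciphertexts with the public and evaluation keys.
  The prover prepares the shared state and evaluates each honest prover homomorphically on its own register.
  It returns the $k$ resulting ciphertexts.
  The verifier decrypts them to strings $a_j\in\{0,1\}^u$, using a default string if decryption fails,
  and decides as in Theorem~\ref{thm:main}.
  Applying correctness $k$ times shows that the completeness error is negligible.

  Fix a polynomial-size cheating prover.
  For every $q\in(\{0,1\}^u)^k$, let $p(\cdot\mid q)$ be the distribution of the decrypted answers
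  when that prover is given fresh encryptions of $q$.
  For all large $n$, this strategy satisfies the hypothesis of Lemma~\ref{lem:round} with $\eta=2^{-\nu^\gamma}$.
  Otherwise, for infinitely many $n$, fix $j$, two question tuples and a value of $(a_i)_{i\ne j}$ violating it.
  A distinguisher can place its challenge in position $j$,
  generate the other keys and ciphertexts itself, run the prover,
  and test whether the other answers decrypt to that value.
  It has polynomial size and advantage greater than $\eta$, a contradiction.

  Thus $p\le2p''$ for a no-signaling strategy $p''$.
  For each fixed $x\in\{0,1\}^n\setminus L$,
  the answers are accepted for $x$ with probability at most $2\cdot2^{-2n-1}$.
  A union bound over $x$ gives $2^{-n}$, however the prover chooses $x$.
\end{proof}

\begin{remark}
  The reduction runs the cheating prover once and treats it as a black box.
  It does not use that the prover obeys quantum mechanics.
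  For example, soundness against classical provers
  requires only that the encryption be secure against classical circuits.
\end{remark}

\section{Concluding remarks} \label{sec:conclusion}

We have shown that the no-signaling principle alone
suffices to verify efficient quantum provers.
The method has several limitations, each of which leaves a question open.
\begin{itemize}
\item
  \emph{Fewer provers.}
  For unbounded honest provers, two already give all of $\PSPACE$~\cite{IKM09,Ito10}.
  Does Theorem~\ref{thm:main} hold with two provers, or with any constant number?
  Lemma~\ref{lem:rare} depends on distant sites being operated by different provers.
  A prover who saw the whole wiring could make all checks of one run fail together.
\item
  \emph{Approximate no-signaling.}
  Lemma~\ref{lem:round} tolerates only exponentially little signaling.
  A protocol tolerating inverse-polynomial signaling
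  would give a statically sound two-message argument for $\QMA$ from polynomially secure encryption.
  The obstacle is the passage from (\ref{eq:expand1}) to (\ref{eq:expand2}),
  where Claim~\ref{claim:site} is applied against factors of exponential size.
\item
  \emph{A faster verifier.}
  The verifier of~\cite{KRR14} checks a classical computation
  in time polylogarithmic in its length, apart from reading the input.
  Ours runs in time polynomial in the length of the quantum computation.
  Is there a succinct version with efficient quantum provers?
\item
  \emph{Honest provers without entanglement.}
  Our honest provers use entanglement both to pass the checks and to receive the witness.
  Whether $\BQP$ has a multi-prover proof system with efficient unentangled provers
  is asked in~\cite{ANTV26}, even for soundness against classical provers only.
  Our method does not address this question.
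\end{itemize}

\begin{thebibliography}{99}
\small

\bibitem{ANTV26}
S.~Aaronson, A.~Natarajan, A.~Tal and \'A.~Vill\'anyi.
A relativizing MIP for BQP. arXiv:2604.11952, 2026.

\bibitem{ABOR00}
W.~Aiello, S.~Bhatt, R.~Ostrovsky and S.~Rajagopalan.
Fast verification of any remote procedure call: short witness-indistinguishable one-round proofs for NP.
ICALP 2000.

\bibitem{ACGH20}
G.~Alagic, A.~M. Childs, A.~B. Grilo and S.-H. Hung.
Non-interactive classical verification of quantum computation. TCC 2020.

\bibitem{AGP06}
P.~Aliferis, D.~Gottesman and J.~Preskill.
Quantum accuracy threshold for concatenated distance-3 codes.
\emph{Quantum Inf. Comput.} 6, 2006.

\bibitem{BMNY26}
M.~Barhoush, T.~Morimae, R.~Nishimaki and T.~Yamakawa.
Separating non-interactive classical verification of quantum computation from falsifiable assumptions.
arXiv:2602.18034, 2026.

\bibitem{BBBEW10}
H.~Barnum, S.~Beigi, S.~Boixo, M.~B. Elliott and S.~Wehner.
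Local quantum measurement and no-signaling imply quantum correlations.
\emph{Phys. Rev. Lett.} 104, 140401, 2010.

\bibitem{BHK05}
J.~Barrett, L.~Hardy and A.~Kent.
No signaling and quantum key distribution.
\emph{Phys. Rev. Lett.} 95, 010503, 2005.

\bibitem{BMW98}
I.~Biehl, B.~Meyer and S.~Wetzel.
Ensuring the integrity of agent-based computations by short proofs.
Mobile Agents 1998.

\bibitem{Bra18}
Z.~Brakerski.
Quantum FHE (almost) as secure as classical. CRYPTO 2018.

\bibitem{CCY20}
N.-H. Chia, K.-M. Chung and T.~Yamakawa.
Classical verification of quantum computations with efficient verifier. TCC 2020.

\bibitem{FV15}
J.~Fitzsimons and T.~Vidick.
A multiprover interactive proof system for the local Hamiltonian problem. ITCS 2015.

\bibitem{GL21}
C.~M. Gilligan-Lee.
Computation in a general physical setting. arXiv:2108.11454, 2021.

\bibitem{GC99}
D.~Gottesman and I.~L. Chuang.
Demonstrating the viability of universal quantum computation using teleportation and single-qubit operations.
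\emph{Nature} 402, 1999.

\bibitem{Gri19}
A.~B. Grilo.
A simple protocol for verifiable delegation of quantum computation in one round. ICALP 2019.

\bibitem{HK20}
D.~Holden and Y.~T. Kalai.
Non-signaling proofs with $O(\sqrt{\log n})$ provers are in PSPACE. STOC 2020. arXiv:1910.02590.

\bibitem{HKP20}
H.-Y. Huang, R.~Kueng and J.~Preskill.
Predicting many properties of a quantum system from very few measurements.
\emph{Nature Physics} 16, 2020.

\bibitem{Ito10}
T.~Ito.
Polynomial-space approximation of no-signaling provers. ICALP 2010. arXiv:0908.2363.

\bibitem{IKM09}
T.~Ito, H.~Kobayashi and K.~Matsumoto.
Oracularization and two-prover one-round interactive proofs against nonlocal strategies. CCC 2009.

\bibitem{Ji16}
Z.~Ji.
Classical verification of quantum proofs. STOC 2016.

\bibitem{KLVY23}
Y.~T. Kalai, A.~Lombardi, V.~Vaikuntanathan and L.~Yang.
Quantum advantage from any non-local game. STOC 2023.

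\bibitem{KRR13}
Y.~T. Kalai, R.~Raz and R.~D. Rothblum.
Delegation for bounded space. STOC 2013.

\bibitem{KRR14}
Y.~T. Kalai, R.~Raz and R.~D. Rothblum.
How to delegate computations: the power of no-signaling proofs. STOC 2014.

\bibitem{KSV02}
A.~Yu. Kitaev, A.~H. Shen and M.~N. Vyalyi.
\emph{Classical and Quantum Computation}. American Mathematical Society, 2002.

\bibitem{Mah18h}
U.~Mahadev.
Classical homomorphic encryption for quantum circuits. FOCS 2018.

\bibitem{Mah18v}
U.~Mahadev.
Classical verification of quantum computations. FOCS 2018.

\bibitem{MW05}
C.~Marriott and J.~Watrous.
Quantum Arthur--Merlin games. \emph{Computational Complexity} 14, 2005.

\bibitem{McK16}
M.~McKague.
Interactive proofs for BQP via self-tested graph states. \emph{Theory of Computing} 12, 2016.

\bibitem{NI26}
Non-interactive classical verification of quantum computation in the plain model.
Preprint, arXiv:2612.40447.

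\bibitem{PR94}
S.~Popescu and D.~Rohrlich.
Quantum nonlocality as an axiom. \emph{Found. Phys.} 24, 1994.

\bibitem{RUV13}
B.~W. Reichardt, F.~Unger and U.~Vazirani.
Classical command of quantum systems. \emph{Nature} 496, 2013.

\bibitem{Ste96}
A.~M. Steane.
Error correcting codes in quantum theory. \emph{Phys. Rev. Lett.} 77, 793, 1996.

\end{thebibliography}

\end{document}
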